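\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Singular isoperimetric regions in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the isoperimetric problem in a Riemannian symmetric space may have no smooth solution. More precisely, for every $q\ge2$ and every sufficiently large $p$, there is a volume for which the isoperimetric region of $\Sp^q\times\R^p$ is unique up to isometries and has exactly one singular boundary point, modelled on a Lawson cone. The singular examples in the literature rely on metrics designed for the purpose. The main tool is a weighted comparison, which resembles the dilation-nondegeneracy used by Agudelo and Rizzi for the Allen-Cahn equation. As a corollary, we obtain examples in compact symmetric spaces.
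\end{abstract}
\maketitle

\section{Introduction}

We study the regularity of the solutions to the isoperimetric problem
\begin{equation}\label{iso}
\min\{P(E):\ E\subset M,\ |E|=v\},
\end{equation}
where $M$ is a complete Riemannian manifold of dimension $n$, $P$ is the perimeter and $|\cdot|$ is the volume. Minimisers are called \emph{isoperimetric regions}. Their boundaries are smooth hypersurfaces of constant mean curvature away from a closed set of dimension at most $n-8$ (see \cite{GMT,Mo03}).

For the Plateau problem, singularities already occur in $\R^8$ (see \cite{BDG}). They are much harder to produce in \eqref{iso}, where there is no boundary datum to force them. In \cite{SZ}, the authors realised the Simons cone as a volume-constrained local minimiser in a nonconvex domain, and asked for a singular global minimiser. The first singular isoperimetric regions in a closed manifold were found by Niu \cite{Niu}. Marshall-Stevens and Niu then obtained a large variety of singular sets \cite{MN1} and, very recently, examples with nonzero mean curvature \cite{MN2}. In these works one starts from a singular hypersurface and builds a metric for which it is isoperimetric.

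This leaves open what happens in the spaces where \eqref{iso} is classically posed:
\begin{center}
\emph{are isoperimetric boundaries in a homogeneous space, or at least in a symmetric space, always smooth?}
\end{center}
They are smooth in the simply connected space forms, in $\Sp^1\times\R^p$ (see \cite{PR}) and in $\Sp^q\times\R$ (see \cite{Pe}), in every dimension. We refer to \cite{HH,Ri} for other spaces. For $\Sp^q\times\R^p$ with $p,q\ge2$, the regions of large volume are products of $\Sp^q$ with a ball (see \cite{RV}), and bounds for the minimum in low dimension are given in \cite{PeRu}. To our knowledge, no singular example was known in any homogeneous space.

We fix some notation. From now on $p,q\ge 2$, $n=p+q$ and
$$M:=\Sp^q\times\R^p,$$
where $\Sp^q\subset\R^{q+1}$ is the unit sphere. We write $\omega_p$ for the volume of the unit ball of $\R^p$. The mean curvature is the sum of the principal curvatures, and is positive for Euclidean balls. The Lawson cone \cite{La} is
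$$\mathcal C_{p,q}:=\{(w,x)\in\R^q\times\R^p:\ (q-1)|x|^2=(p-1)|w|^2\}.$$

Our main result answers the above question in the negative.

\begin{theorem}\label{main}
For every $q\ge2$ there exists $p_0(q)$ such that the following holds in $M=\Sp^q\times\R^p$ for all $p\ge p_0(q)$.
\begin{enumerate}
\item For every $v\in(0,4^p\omega_p]$, the isoperimetric region $E_v$ of volume $v$ is unique up to isometries of $M$.
\item There exists $v_*\in(2^p\omega_p,4^p\omega_p)$ such that $\partial E_{v_*}$ has exactly one singular point. The tangent cone at this point is $\mathcal C_{p,q}$.
\item The mean curvature of $\partial E_{v_*}$ is $(1+o(1))\,p/\pi$ as $p\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item The restriction $q\ge2$ is sharp, since the isoperimetric regions of $\Sp^1\times\R^p$ are smooth for every $p$.
\item The number $p_0(q)$ comes from a compactness argument and is not explicit. We do not determine the least dimension of a symmetric space with a singular isoperimetric region.
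\end{itemize}
\end{remark}

Let us describe the proof. Small isoperimetric regions are topological balls, while large ones wrap around $\Sp^q$. The topology can change either by a jump between two smooth minimisers of the same volume, or by passing through a singular minimiser. Hence the main point is uniqueness. The difficulty is that, close to the transition, the boundary has a neck of arbitrarily small size, so that two minimisers need not be small normal graphs over each other.

We overcome this with a weighted comparison, which resembles a linear condition used by Agudelo and Rizzi \cite{AR}. They construct solutions to the Allen-Cahn equation near minimal hypersurfaces asymptotic to a cone, assuming only \emph{dilation-nondegeneracy}: no Jacobi field decays faster than the one generated by dilations. This property makes the Jacobi operator tractable in spaces with a power weight, chosen according to the indicial roots of the cone. On $\mathcal C_{p,q}$, the function $|x|^{-\gamma}$ is a Jacobi field when $\gamma(n-3-\gamma)=n-2$. The two roots satisfy $\gamma_-=1+o(1)$ and $\gamma_+=n-4+o(1)$, and $\gamma_-$ corresponds to the dilations of the neck.

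We describe two minimisers as $\{|x|<f\}$ and $\{|x|<\hat f\}$ and measure their distance by
$$\max|f^\alpha-\hat f^\alpha|,\qquad \alpha:=\frac{p-1}{1000}.$$
At the linear level, this is the weighted norm with rate $\alpha-1\in(\gamma_-,\gamma_+)$. Dilation-nondegeneracy suggests that such a norm cannot concentrate on the neck. Proposition \ref{prop-comp} proves this directly for the nonlinear equation, even when the two regions have different topology. What remains is a linear problem in Gauss space, whose kernel is explicit. No theorem of \cite{AR} is needed.

Barriers built from powers of $|x|$ go back to \cite{BDG}; see also \cite{DP}. A similar change of topology through a cone has been proposed for black holes and black strings in \cite{Kol}, and studied by a formal expansion in large dimension in \cite{ES}.

The paper is organised as follows. Section 2 contains the known facts that we use and the reduction to a planar curve. In Section 3 we give two applications of Theorem \ref{main}. Section 4 is devoted to ODE estimates. We prove point (1) of Theorem \ref{main} in Section 5, and points (2) and (3) in Section 6.

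\section{Regularity theory and symmetry}

We always take the open representative of an isoperimetric region whose boundary is the support of the perimeter measure. The following facts are standard; see \cite{GMT,Mo03,MR,Ri}.

\begin{theorem}\label{known}
In $M=\Sp^q\times\R^p$ the following holds.
\begin{enumerate}
\item Isoperimetric regions exist for every $v>0$ and are bounded. If a sequence of them lies in a fixed compact set and their volumes tend to $v>0$, then a subsequence converges in $L^1$ to an isoperimetric region of volume $v$, and the boundaries converge in the Hausdorff distance.
\item Outside a closed set of dimension at most $n-8$, $\partial E$ is an analytic hypersurface $\Sigma$ of constant mean curvature $H$. The blow-ups at any boundary point subconverge to an area minimising cone, smoothly near its regular points. If this cone lies in a half-space, then the point is regular.
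\item For every Lipschitz function $\phi$ with compact support in $\Sigma$ and zero mean,
\begin{equation}\label{stab}
\mathcal Q(\phi):=\int_\Sigma|\nabla\phi|^2-\big(|A_\Sigma|^2+{\rm Ric}(\nu,\nu)\big)\phi^2\ge0 .
\end{equation}
This extends to locally constant functions of zero mean. Since ${\rm Ric}\ge0$, it follows that $\Sigma$ is connected if $H\neq0$.
\end{enumerate}
\end{theorem}

We write points of $M$ as $(y,x)$. A point of $\partial E$ where $|x|$ is largest is regular, and comparison with a cylinder there gives $H>0$. Fix $y_0\in\Sp^q$ and set $\theta:={\rm dist}(y,y_0)$ and $s:=|x|$. The next lemma is of a classical type (see \cite{HH,PR}). We prove it by polarisation, following \cite{BS}.

\begin{lemma}\label{lem-sym}
After an isometry, every isoperimetric region has the form $E=\{s<f(\theta)\}$, with $f:[0,\pi]\to[0,\infty)$ nonincreasing.
\end{lemma}

\begin{proof}
Let $\rho$ be the reflection in a hyperplane of $\R^p$ or in an equator of $\Sp^q$, and let $\Pi^\pm\subset M$ be the two sides of the mirror. The set
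$$E^\rho:=\big((E\cup\rho E)\cap\Pi^+\big)\cup\big((E\cap\rho E)\cap\Pi^-\big)$$
has the volume of $E$ and no larger perimeter, so it is isoperimetric. Its boundary shares an open regular piece with $\partial E$ or with $\partial(\rho E)$. The regular parts are analytic and connected, and they remain connected after a closed set of dimension at most $n-8$ is removed. Hence $E^\rho=E$ or $E^\rho=\rho E$. In other words, one of the sets $E\cap\Pi^+$ and $\rho E\cap\Pi^+$ contains the other.

After an isometry, $\int_Ex=0$ and $\int_Ey$ is a nonnegative multiple of $y_0$. Comparing first moments, we get $\rho E\cap\Pi^+\subset E$ whenever $(y_0,0)\in\overline{\Pi^+}$. Therefore a point of $E$ stays in $E$ when $x$ or $y$ is moved without increasing $s$ or $\theta$.
\end{proof}

We call such a region \emph{normalised}, and we call $f$ its \emph{profile}. Its boundary is generated by a monotone curve in the $(\theta,s)$ plane, which starts on $\{\theta=0,\ s>0\}$. According to the endpoint $(\theta_e,s_e)$ of the curve, there are three types:
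$$
\text{(B)}\quad \theta_e<\pi,\ s_e=0;\qquad\quad
\text{(T)}\quad \theta_e=\pi,\ s_e>0;\qquad\quad
\text{(S)}\quad \theta_e=\pi,\ s_e=0.
$$

\begin{lemma}\label{lem-types}
Regions of type {\rm(B)} or {\rm(T)} have smooth boundary. For type {\rm(S)}, the only singular point is $o:=(-y_0,0)$, and the tangent cone at $o$ is $\mathcal C_{p,q}$.
\end{lemma}

\begin{proof}
The region is $O(q)\times O(p)$-invariant and contains $(y_0,0)$. At a boundary point other than $o$, a tangent cone splits off the tangent space to the orbit. The remaining factor is either a minimising cone in $\R^2$, or an $O(d)$-invariant minimising cone in $\R^{d+1}$ with $d\in\{p,q\}$. In both cases it is flat, since the equator is the only minimal latitude of $\Sp^d$.

The point $o$ lies on $\partial E$ exactly for type (S). A tangent cone at $o$ is a union of cones $\{|x|=c|w|\}$, and only $\mathcal C_{p,q}$ among these is minimal.
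\end{proof}

\section{Some applications of Theorem \ref{main}}

\subsection{Compact symmetric spaces}
Let $p$, $q$ and $v_*$ be as in Theorem \ref{main}, and set $M_L:=\Sp^q\times(\R^p/L\mathbb Z^p)$.

\begin{corollary}\label{cor-torus}
For $L$ large enough, the isoperimetric region of volume $v_*$ in $M_L$ is unique up to isometries and has exactly one singular boundary point.
\end{corollary}

\begin{proof}
For large $L$, the region $E_{v_*}$ embeds in $M_L$. Hence any isoperimetric region $F\subset M_L$ of volume $v_*$ satisfies $P(F)\le P(E_{v_*})$. Since ${\rm Ric}\ge0$, the Heintze-Karcher inequality (see \cite{Ri}) bounds the absolute value of its mean curvature by $P(F)/\min\{|F|,|M_L\setminus F|\}$. By the monotonicity formula, $\partial F$ is then covered by a number of unit balls which is independent of $L$.

Thus, for large $L$ and each $i$, some slab $\{a_i<x_i<a_i+1\}$ misses $\partial F$. This slab is connected and has volume larger than $v_*$, so it misses $F$. Cutting along these slabs, we lift $F$ to a subset of $M$ with the same volume and perimeter. By Theorem \ref{main}, the lift is congruent to $E_{v_*}$.
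\end{proof}

\subsection{The Allen-Cahn energy}
By Modica's theorem \cite{Mod}, in its version for closed manifolds, mass-constrained minimisers of the Allen-Cahn energy subconverge in $L^1$ to $2\chi_F-1$, with $F$ isoperimetric. Corollary \ref{cor-torus} identifies $F$ and gives the following.

\begin{corollary}
Let $L$ be large and let $u_\eps$ minimise $\int_{M_L}\frac\eps2|\nabla u|^2+\frac1{4\eps}(1-u^2)^2$ under the constraint $\int_{M_L}u=2v_*-|M_L|$. Then, up to isometries, $u_\eps\to2\chi_{E_{v_*}}-1$ in $L^1(M_L)$ as $\eps\to0$. In particular, every limit interface is singular.
\end{corollary}

\section{Analysis of the profile curve}

In the rest of the paper $q\ge2$ is fixed, $p$ is large and
$$N:=p-1,\qquad k:=q-1\ge1 .$$
The constants $c,C>0$ depend only on $q$. The symbol $o(1)$ refers to $p\to\infty$, uniformly in the region. All regions are normalised isoperimetric regions of volume at most $4^p\omega_p$. To each of them we associate the length
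$$R:=\frac{n-1}{H}=\frac{N+q}{H}.$$

We parametrise the profile curve by arclength, starting from $\theta=0$. Thus $\dot\theta=\cos\varphi$ and $\dot s=-\sin\varphi$, with $\varphi\in[0,\pi/2]$. The principal curvatures are
$$\kappa_1=\dot\varphi,\qquad\kappa_s=\frac{\cos\varphi}{s},\qquad\kappa_\theta=\cot\theta\,\sin\varphi,$$
and they satisfy
\begin{equation}\label{cmc}
\kappa_1+N\kappa_s+k\kappa_\theta=H .
\end{equation}
By smoothness and monotonicity, $\varphi=0$ and $\kappa_1=\kappa_\theta\ge0$ at the initial point. At an endpoint of type (T), $\varphi=0$ and $\kappa_1=\kappa_\theta\le0$. At an endpoint of type (B), $\varphi=\pi/2$ and $\kappa_1=\kappa_s$.

\begin{lemma}\label{lem-alex}
Along the curve, $\kappa_\theta\le 1/R\le\kappa_s$. Moreover, $f(0)\ge RN/(N+q)$.
\end{lemma}

\begin{proof}
At the initial point $H\ge N\kappa_s=N/f(0)$, which is the last claim. Set $a:=\inf\kappa_s\in[0,H/N]$ and $b:=\sup\kappa_\theta\in[0,\infty)$. Equation \eqref{cmc} gives
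$$
(\sin^k\theta\,\sin\varphi)^{\displaystyle\cdot}=(H-N\kappa_s)\sin^k\theta\ \dot\theta,
\qquad
(s^N\cos\varphi)^{\displaystyle\cdot}=(H-k\kappa_\theta)\,s^N\dot s .
$$
We integrate the first identity from the initial point. Since $q\cos\theta\int_0^\theta\sin^k\le\sin^q\theta$ for $\theta\le\pi/2$, and $\kappa_\theta\le0$ for $\theta\ge\pi/2$, we obtain
\begin{equation}\label{ab1}
qb\le H-Na .
\end{equation}
Integrating the second identity from the endpoint, we find
$$s^N\cos\varphi\ge s_e^N+(H-kb)\frac{s^p-s_e^p}{p}.$$
If $s_e>0$, then $N/s_e\ge H$. So in all cases $s_e^N\ge(H-kb)s_e^p/p$, and therefore
\begin{equation}\label{ab2}
pa\ge H-kb .
\end{equation}
Since $qp-kN=n-1$, inequalities \eqref{ab1} and \eqref{ab2} give $a\ge H/(n-1)$. Then \eqref{ab1} gives $b\le H/(n-1)$.
\end{proof}

In particular, $\cos\varphi>0$ where $s>0$. So $f$ is continuous on $[0,\pi]$ and smooth where it is positive. With $W:=\sqrt{1+f'^2}=1/\cos\varphi$, equation \eqref{cmc} and Lemma \ref{lem-alex} read
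\begin{equation}\label{ode}
HfW=N-\frac{ff''}{W^2}-k\cot\theta\,ff',\qquad\quad f\le fW\le R .
\end{equation}
The last inequality says that $\sqrt{R^2-f^2}$ is $1$-Lipschitz. Hence
\begin{equation}\label{low}
f(\theta)^2\ge R^2-\big(\theta+R\sqrt{2q/N}\big)^2\qquad\forall\,\theta\in[0,\pi].
\end{equation}
The volume is $|E|=\omega_p|\Sp^k|\int_0^\pi f^p\sin^k\theta\,d\theta$. Using $f\le R$, and \eqref{low} for $\theta\le N^{-1/2}$, we get
\begin{equation}\label{vol}
|E|\le|\Sp^q|\,\omega_pR^p,\qquad\text{and}\qquad |E|\ge cN^{-q/2}\omega_pR^p\quad\text{if }R\ge1 .
\end{equation}
As a consequence, $R\le5$ for all the regions under consideration.

\begin{lemma}\label{lem-decay}
There exists $\ell=\ell(q)>0$ such that
\begin{equation}\label{decay}
f(\theta)^N\le R^N\exp\Big(1-\frac{\sqrt N\,\theta}{\ell R}\Big)\qquad\forall\,\theta\in[0,\pi].
\end{equation}
Moreover, $f'<0$ in $(0,\theta_e)$, and $f''(\pi)>0$ for type {\rm(T)}.
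\end{lemma}

\begin{proof}
We have $|A_\Sigma|^2\ge N\kappa_s^2\ge N/R^2$. Hence, for $\phi=\phi(\theta)$, the quantity $\mathcal Q(\phi)$ is at most a positive multiple of
$$\int\Big(\frac{\phi'^2}{W}-\frac N{R^2}W\phi^2\Big)f^N\sin^k\theta\,d\theta\le\int\Big(\phi'^2-\frac N{R^2}\phi^2\Big)f^N\sin^k\theta\,d\theta .$$
Let $d:=\ell R/\sqrt N$, and suppose that $f^N(\theta+d)>e^{-1}f^N(\theta)$ for some interval $[\theta,\theta+d]\subset[0,\pi]$. On the middle third of this interval, the weight $f^N\sin^k\theta$ varies by a factor at most $2^ke$, by concavity of the sine. Take $\ell^2>2^ke(6\pi)^2$. Then the first Dirichlet eigenfunction of each half of the middle third makes $\mathcal Q$ negative. A combination of the two has zero mean, which contradicts \eqref{stab}. So $f^N$ drops by a factor $e$ on every interval of length $d$, and \eqref{decay} follows.

Since $f(0)^N\ge e^{-q}R^N$, the profile is not constant for large $p$. If $f'=0$ at a point of $(0,\theta_e)$, then $f''=0$ there by monotonicity. So $f=N/H$ at that point, and $f$ is constant by ODE uniqueness, a contradiction. Finally, if $f(\pi)>0$ and $f''(\pi)=0$, then $f$ touches the constant solution $N/H$ from above at $-y_0$. This is excluded by the strong maximum principle on $\Sp^q$.
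\end{proof}

\begin{lemma}\label{lem-ks}
For every $\delta\in(0,\pi/2]$ there exists $C_\delta=C(q,\delta)$ such that $N\kappa_s\le H+C_\delta$ on the part of the curve where $\theta\le\pi-\delta$.
\end{lemma}

\begin{proof}
Take $C_\delta:=k\cot(\delta/2)+4/\delta$, and suppose that the bound fails at some point. Wherever $N\kappa_s>H+C_\delta$ and $\theta\le\pi-\delta/2$, equation \eqref{cmc} gives $\dot\varphi=\kappa_1<-4/\delta$, and so
$$\dot\kappa_s=\frac{\sin\varphi}{s}(\kappa_s-\kappa_1)\ge0 .$$
Thus both inequalities persist as long as $\theta\le\pi-\delta/2$. The curve cannot end in this range, because $\varphi$ is decreasing and would have to end at $\pi/2$. Hence $\dot\varphi<-4/\delta$ on an arc of length at least $\delta/2$. This is impossible, since $\varphi\in[0,\pi/2]$.
\end{proof}

The next estimate holds across the neck, whatever its size. It is the step which requires $q\ge2$. We set
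$$Y:=-\frac{\kappa_1}{\kappa_s}=\frac{ff''}{W^2},\qquad D:=N-\frac H{\kappa_s}=N-HfW,\qquad\beta:=\frac12-\frac{\sin^2\varphi}{20},$$
and $D_+:=\max\{D,0\}$.

\begin{lemma}\label{lem-Y}
Wherever $f>0$, we have $Y\le\beta D_++C$.
\end{lemma}

\begin{proof}
Let $Z:=\kappa_\theta/\kappa_s=s\cot\theta\tan\varphi$, so that \eqref{cmc} becomes $Y=D+kZ$. For $\theta\le\pi/2$, Lemmas \ref{lem-alex} and \ref{lem-ks} give $Z\le1$ and $D\le C_{\pi/2}R$, hence $Y\le C$.

For $\theta\ge\pi/2$ we have $Y\le D<N$. We claim that
$$Y<B:=\beta D+1$$
on this part of the curve. First we check the claim near the endpoint.
\begin{itemize}
\item For type (T), at the endpoint $Z=-Y$, $D\ge0$ and $\beta=1/2$. So $Y=D/q\le D/2<B$.
\item For type (B), at the endpoint $Y=-1\le D$. So $B\ge1/2>Y$.
\item For type (S), the blow-ups at $o$ converge to $\mathcal C_{p,q}$, smoothly away from the vertex. Thus $s\kappa_1\to0$, while $\cos\varphi$ has a positive limit. So $Y\to0$ and $\liminf B\ge1$.
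\end{itemize}

If the claim fails, there is a last point with $\theta\ge\pi/2$ where $Y=B$. At this point $\partial(Y-B)\le0$, where $\partial$ denotes the arclength derivative multiplied by $s/\sin\varphi$. From $\partial s=-s$, $\partial\theta=s\cot\varphi$ and $\partial\varphi=-Y\cot\varphi$ we compute
$$\partial D=(N-D)(1+Y),\qquad\partial\beta=\frac{Y\cos^2\varphi}{10},\qquad\partial Z=-Z(1+Y)-s^2-Z(Y+Z)\cot^2\varphi .$$
Therefore
$$\partial Y=(N-Y)(1+Y)-ks^2+(D-Y)(Y+Z)\cot^2\varphi .$$
At our point $\beta D+1=Y\le D$, so $D$ and $Y$ are positive. Since $k\ge1$,
$$Y+Z=\frac{(k+1)Y-D}{k}\ge\frac{2Y-D}{k}\ge-\frac{D\sin^2\varphi}{10}.$$
Moreover, $N-Y-\beta(N-D)=(1-\beta)N-1\ge N/2-1$. It follows that
$$
\begin{aligned}
\partial(Y-B)&\ge(1+Y)\Big(\frac N2-1\Big)-ks^2-\frac{(D-Y)D+YD}{10}\cos^2\varphi\\
&\ge\Big(2+\frac{9D}{20}\Big)\Big(\frac N2-1\Big)-25k-\frac{DN}{10}\ \ge\ N-2-25k>0,
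\end{aligned}
$$
which is a contradiction.
\end{proof}

Finally, we locate the transition between the types.

\begin{lemma}\label{lem-pi}
If $f(\pi)=0$, then $R\le\pi+o(1)$. If $\theta_e=\pi$, then $R\ge\pi-o(1)$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{low}. For the second one, fix $\delta>0$. By Lemma \ref{lem-ks}, on $[0,\pi-\delta]$ we have
$$fW\ge R_\delta:=\frac{R}{1+(q+5C_\delta)/N}.$$
By \eqref{decay}, $f<R_\delta$ for $\theta\ge\theta_\delta$, where $\theta_\delta=C(q,\delta)/\sqrt N$. On $[\theta_\delta,\pi-\delta]$ the function $\sqrt{R_\delta^2-f^2}$ then has derivative at least $1$. Hence $\pi-\delta-\theta_\delta\le R$, and $\delta$ is arbitrary.
\end{proof}

\section{Uniqueness of the isoperimetric regions}

In this section we prove point (1) of Theorem \ref{main}. We first show that the distance between two profiles is controlled by what happens for $\theta=O(R/\sqrt N)$. Then we analyse this zone by a blow-up.

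\subsection{The weighted comparison}
Recall that $\alpha=N/1000$.

\begin{proposition}\label{prop-comp}
There exists $\xi_0=\xi_0(q)$ with the following property. Let $f$ and $\hat f$ be two profiles, with mean curvatures $H$ and $\hat H$, and let $R=(n-1)/H$. Assume that $\lambda:=\max(f^\alpha-\hat f^\alpha)$ is positive and is attained at $\bar\theta$. Then
$$\text{either}\qquad\bar\theta\le\frac{\xi_0R}{\sqrt N}\qquad\text{or}\qquad\lambda\le R^{\alpha+1}|H-\hat H| .$$
\end{proposition}

\begin{proof}
We may assume that $\bar\theta>0$. Quantities with a hat refer to $\hat f$.

\smallskip
\emph{Step 1: $\hat f(\bar\theta)>0$.} By \eqref{ode}, $\hat f^2$ is Lipschitz. So, if $\hat f(\bar\theta)=0$, then $\hat f^\alpha=o(|\theta-\bar\theta|^2)$ as $\theta\to\bar\theta$, because $\alpha>4$. On the other hand $f(\bar\theta)>0$, and by Lemma \ref{lem-decay} either $f'(\bar\theta)<0$, or $\bar\theta=\pi$ and $f''(\pi)>0$. In both cases $f^\alpha-\hat f^\alpha>\lambda$ slightly to the left of $\bar\theta$, a contradiction.

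\smallskip
\emph{Step 2: the inequality at the maximum point.} From now on, all functions are evaluated at $\bar\theta$. Set
$$z:=\Big(\frac{\hat f}f\Big)^{\alpha-1}\in(0,1),\qquad\tau:=\frac1{\alpha-1},\qquad\sigma:=\sin^2\varphi,\qquad\hat\sigma:=\sin^2\hat\varphi .$$
Note that $zf/\hat f=z^{1-\tau}$. The first and second order conditions at the maximum are
$$f'=z\hat f',\qquad zf\hat f''\ge ff''-(\alpha-1)(z^{1-\tau}-z^2)\hat f'^2 .$$
In particular,
$$W_z:=z\hat W=\sqrt{z^2+f'^2},\qquad\hat\sigma=\frac{f'^2}{W_z^2},\qquad1-\frac{W^2}{\hat W^2}=(1-z^2)\hat\sigma .$$
We multiply equation \eqref{ode} for $\hat f$ by $zf/\hat f$ and subtract the equation for $f$. The terms with $\cot\theta$ cancel, and we get
\begin{equation}\label{sub}
f\hat HW_z-fHW\le-N(1-z^{1-\tau})+Y(1-z^2)\hat\sigma+(\alpha-1)(z^{1-\tau}-z^2)\hat\sigma .
\end{equation}
This also holds if $\bar\theta=\pi$. In that case both profiles are smooth and even about $\pi$, the term $\cot\theta\,f'$ is to be read as $f''$, and $z\hat f''\ge f''$.

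By concavity, $z^{1-\tau}\le z+\tau(1-z)$. Moreover,
$$W-W_z=(1-z)\chi,\qquad\text{where}\quad\chi:=\frac{1+z}{W+W_z}.$$
Since $N\tau\le C$, inequality \eqref{sub} yields
\begin{equation}\label{key}
fW_z(H-\hat H)\ge(1-z)\big(G-Y(1+z)\hat\sigma-\alpha z\hat\sigma-C\big),\qquad G:=N-fH\chi .
\end{equation}

\smallskip
\emph{Step 3: $G$ absorbs the other terms.} Since $W_z\ge zW$, we have $\chi\le1/W\le1$. Using also $fH=(N+q)f/R$ and $f\le R$, we find
\begin{equation}\label{G}
G+q\ge\max\Big\{D_+,\ N(1-\chi),\ N\Big(1-\frac fR\Big)\Big\}.
\end{equation}

We claim that
\begin{equation}\label{two}
\beta(1+z)\hat\sigma=\Big(1-\frac\sigma{10}\Big)\frac{1+z}2\,\hat\sigma\le\frac{79}{80},\qquad\quad z\hat\sigma\le6(1-\chi).
\end{equation}
The first inequality is clear if $z\le1/2$ or $\sigma\ge1/8$. In the remaining case, $\hat\sigma\le\sigma/z^2\le1/2$. The second inequality is clear if $|f'|\ge1$, since then $\chi\le1/\sqrt2$. If $|f'|\le1$, then
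$$z\hat\sigma\le\frac{f'^2}{W_z}\le2(W_z-z)\le2(W+W_z)(1-\chi)\le6(1-\chi).$$

By Lemma \ref{lem-Y}, \eqref{G} and \eqref{two},
$$Y(1+z)\hat\sigma\le\frac{79}{80}(G+q)+C,\qquad\alpha z\hat\sigma\le\frac6{1000}(G+q).$$
We insert these bounds in \eqref{key}. Since $fW_z\le R$ and $\frac1{80}-\frac6{1000}\ge\frac1{160}$, we obtain
\begin{equation}\label{final}
R|H-\hat H|\ge(1-z)\Big(\frac N{160}\Big(1-\frac fR\Big)-C\Big).
\end{equation}

If the last bracket is at least $2$, we use
$$1-z\ge1-\Big(\frac{\hat f}f\Big)^{\alpha/2}\ge\frac\lambda{2f^\alpha}\ge\frac{\lambda}{2R^\alpha}$$
to get the second alternative. Otherwise $f\ge R(1-C/N)$, so $f^N\ge cR^N$, and \eqref{decay} gives the first alternative.
\end{proof}

\subsection{The Gaussian limit}
We dilate $\Sp^q$ by the factor $\sqrt N/R$ and use normal coordinates $\xi\in\R^q$ at $y_0$, so that $|\xi|=\sqrt N\theta/R$. Since $R\le5$, the dilated metrics converge locally smoothly to the Euclidean one. We write
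$$f=Re^{-g/N}.$$
Then $W^2=1+N^{-1}e^{-2g/N}|\nabla g|^2$ and, in an orthonormal frame, equation \eqref{ode} becomes
\begin{equation}\label{geq}
e^{-2g/N}\Big(\delta_{ij}-\frac{e^{-2g/N}g_ig_j}{NW^2}\Big)\Big(g_{ij}-\frac{g_ig_j}N\Big)=HR\,e^{-g/N}W-N .
\end{equation}
Write $HR=N+q+\eta$. Here $\eta=0$, but we will also rescale a second profile with the same $R$. As a function of $(\eta,g,\nabla g)$, the right-hand side of \eqref{geq} converges locally smoothly to $q+\eta-g+\frac12|\nabla g|^2$.

\begin{lemma}\label{lem-gauss}
Along any sequence of regions with $p\to\infty$, we have $g\to|\xi|^2/2$ in $C^{2,1/2}_{loc}(\R^q)$, and
\begin{equation}\label{volas}
|E|=(1+o(1))\,(2\pi/N)^{q/2}\,\omega_pR^{n}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r:=|\xi|$. By Lemma \ref{lem-alex}, $0\le g(0)\le q$, and $\sin\varphi\le R^{-1}\tan\theta$ for $\theta<\pi/2$. By \eqref{low}, $f/R\to1$ for bounded $r$. Hence, on bounded sets,
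$$0\le g_r=\sqrt N\,\frac Rf\tan\varphi\le(1+o(1))\,r .$$
Thus $g$ is locally bounded in $C^1$, and the leading coefficients in \eqref{geq} tend to $\delta_{ij}$ locally uniformly. By the Calder\'on-Zygmund and Schauder estimates, a subsequence converges in $C^{2,1/2}_{loc}$ to a radial solution, still denoted by $g$, of
$$\Delta g=q-g+\tfrac12|\nabla g|^2 .$$

Set $a:=g-g_r^2/2$ and $b:=1-g_r/r\in[0,1]$. The inequality $fW\le R$ gives $a\ge0$, and \eqref{decay} gives $g\ge r/\ell-1$. The equation is equivalent to the first of the following identities, and implies the second:
$$(r^qb)_r=r^ka,\qquad(e^{-g}a)_r=-kb\,g_re^{-g}.$$
Since $0\le a\le g$, we have $e^{-g}a\to0$ at infinity. So the second identity gives $\sup a\le k\sup b$, while the first gives $q\sup b\le\sup a$. As $k<q$, we conclude that $a=b=0$, that is $g=r^2/2$.

Formula \eqref{volas} follows by dominated convergence, thanks to \eqref{decay}.
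\end{proof}

\subsection{Proof of point (1) of Theorem \ref{main}}
Assume by contradiction that, along a sequence $p\to\infty$, there are two normalised regions of the same volume with profiles $f\ne\hat f$. By \eqref{volas}, $(R/\hat R)^n\to1$, and so
$$\eta:=R(\hat H-H)=(n-1)\big(R/\hat R-1\big)\to0 .$$
We rescale both profiles with $R$, writing $f=Re^{-g/N}$ and $\hat f=Re^{-\hat g/N}$. By Lemma \ref{lem-gauss}, both $g$ and $\hat g$ converge to $|\xi|^2/2$. By \eqref{decay}, both are bounded below by $c|\xi|-C$. Set
$$\Lambda:=R^{-\alpha}\max|f^\alpha-\hat f^\alpha|=\max\big|e^{-g/1000}-e^{-\hat g/1000}\big|>0,\qquad h_p:=\frac{\hat g-g}{\Lambda+|\eta|}.$$
On any fixed compact set, $h_p$ is defined for large $p$, and $|h_p|\le1000\,e^{\max\{g,\hat g\}/1000}$.

Subtracting the two equations \eqref{geq}, we get a linear elliptic equation for $h_p$. By the Schauder estimates, a subsequence converges in $C^2_{loc}$ to a radial function $h$ such that
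\begin{equation}\label{OU}
\Delta h-\xi\cdot\nabla h+h=\eta_\infty:=\lim\frac\eta{\Lambda+|\eta|},\qquad|h|\le1000\,e^{|\xi|^2/2000}.
\end{equation}

The volumes agree, so $e^{-pg/N}-e^{-p\hat g/N}$ has zero integral over the dilated sphere. By the mean value theorem applied to $t\mapsto t^{1000p/N}$, the modulus of this function is at most $C\Lambda e^{-c|\xi|}$. Dividing by $\Lambda+|\eta|$ and using dominated convergence, we get
\begin{equation}\label{mean}
\int_{\R^q}h\,d\mu=0,\qquad d\mu:=e^{-|\xi|^2/2}d\xi .
\end{equation}

The growth bound in \eqref{OU} shows that $h\in L^2(\mu)$, and allows us to test the equation with any Hermite polynomial $\Phi$. If $\Phi$ has degree $j$, this gives
$$(1-j)\int h\Phi\,d\mu=\eta_\infty\int\Phi\,d\mu .$$
For $j=0$, \eqref{mean} yields $\eta_\infty=0$. Hence $h$ is orthogonal to all Hermite polynomials of degree $j\neq1$. Being radial, it is also orthogonal to those of degree $1$. Therefore $h=0$ and $|\eta|=o(\Lambda)$.

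Now we apply Proposition \ref{prop-comp} at a point where $\Lambda$ is attained, exchanging $f$ and $\hat f$ if necessary. The second alternative would give $\Lambda\le(1+o(1))|\eta|$, which is false. So $\Lambda$ is attained at points with $|\xi|\le2\xi_0$. At these points $|\hat g-g|\ge1000\Lambda\,e^{\min\{g,\hat g\}/1000}\ge\Lambda$, so that $|h_p|\ge1-o(1)$. This contradicts $h=0$. \qed

\section{The singular region}

We conclude with the proof of points (2) and (3) of Theorem \ref{main}. Fix a large $p$ and let $I:=[2^p\omega_p,4^p\omega_p]$. For $v\in I$, let $E_v$ be the normalised isoperimetric region of volume $v$, which is unique by Section 5.

All these regions lie in $\{s\le5\}$, and a limit of normalised regions is normalised. By uniqueness and point (1) of Theorem \ref{known}, $E_v$ depends continuously on $v$ in $L^1$, and so does $\partial E_v$ in the Hausdorff distance. Hence the disjoint sets
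$$I_B:=\{v\in I:\ o\notin\overline{E_v}\},\qquad I_T:=\{v\in I:\ o\in E_v\},$$
which correspond to the types (B) and (T), are open in $I$.

If $v=2^p\omega_p$, then $R\le2+o(1)$ by \eqref{vol}, so $v\in I_B$ by Lemma \ref{lem-pi}. If $v=4^p\omega_p$, then $R\ge4-o(1)$, so $v\in I_T$ by the same lemma. Since $I$ is connected, there exists $v_*\in I\setminus(I_B\cup I_T)$.

The region $E_{v_*}$ is of type (S). By Lemma \ref{lem-types}, its only singular point is $o$, with tangent cone $\mathcal C_{p,q}$. This proves (2). Finally, both statements of Lemma \ref{lem-pi} apply to $E_{v_*}$. So $R=\pi+o(1)$, that is $H=(1+o(1))\,p/\pi$. This proves (3). \qed

\end{document}
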